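\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Double exponential growth on the torus]
{Double exponential growth for smooth 2d Euler dynamics on the torus in the presence of a Lipschitz strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2d Euler equation on the torus with an external incompressible strain that is Lipschitz uniformly in time. We construct a smooth solution whose vorticity gradient grows as a double exponential for all time. Such a strain by itself can produce only exponential growth, and no solution of this equation grows faster than a double exponential. The strain can be taken arbitrarily small in the uniform norm.
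\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The vorticity of an ideal incompressible fluid on the torus $\T^2=\R^2/(8\mathbb Z)^2$ satisfies
\begin{equation}\label{euler}
\theta_t+u\cdot\nabla\theta=0,\qquad u=2\pi\nabla^\perp\Delta^{-1}\theta,\qquad z=(x,y),\quad \nabla^\perp=(-\partial_y,\partial_x).
\end{equation}
Here $\Delta^{-1}$ ignores the mean of $\theta$. The period and the factor $2\pi$ are chosen for convenience. Smooth solutions exist globally, and the argument of Wolibner \cite{Wo} (see also \cite{MB}) bounds $\nabla\theta$ by a double exponential in time. This bound comes from a feedback: the gradient of $u$ can be as large as $\log\|\nabla\theta\|_\infty$, and it is also the rate at which $\nabla \theta$ grows. A central question is whether a smooth solution can sustain this feedback forever.

If the fluid has a boundary, it can. This was proved by Kiselev and \v Sver\'ak \cite{KS} for the disc, and Zlato\v s \cite{Z2} reached the maximal rate on the half-plane. In these examples the boundary acts as a jump of vorticity which is infinitely sharp from the start. Without a boundary, the flow has to create the sharp fronts that drive it, and much less is known. We refer to \cite{D1,JYZ} for superlinear growth and to \cite{D2} for fast growth on finite time intervals. On the torus, Zlato\v s \cite{Z1} obtained exponential growth of the gradient for $C^{1,\alpha}$ data and of the Hessian for smooth data. Recently, Chen and Zhang \cite{CZ} found a smooth solution on the plane with double exponential growth. It consists of infinitely many components of increasing size, and both its velocity and its velocity gradient are unbounded already at $t=0$. Their lower bounds for solutions of finite energy are of the form $e^{o(t)}$.

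Our starting point is the paper \cite{D3}, in which Denisov relaxed the problem by allowing an external incompressible strain $S$:
\begin{equation}\label{strained}
\theta_t+(u+S)\cdot\nabla\theta=0,\qquad u=2\pi\nabla^\perp\Delta^{-1}\theta,\qquad \theta(\cdot,0)=\theta_0.
\end{equation}
He constructed two vortex patches that approach each other at a double exponential rate. His strain is log-Lipschitz and satisfies $|S(z,t)|\lesssim|z|$, where the origin is the point of merging. Since the vorticity is a patch, the sharp fronts are again part of the data.

We show that the double exponential rate is attained in \eqref{strained} by \emph{smooth} vorticity and with a strain that is \emph{Lipschitz} everywhere.

\begin{theorem}\label{main}
There are absolute constants $C,c>0$ with the following property. For every $\varepsilon>0$ one can find $\theta_0\in C^\infty(\T^2)$ with $0\le\theta_0\le1$ and a divergence-free field $S(z,t)$ on $\T^2\times[0,\infty)$, smooth in $z$ and piecewise smooth in $t$, such that
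\begin{equation}\label{lip}
\sup_{t\ge0}\|S(t)\|_{L^\infty}\le\varepsilon,\qquad \sup_{t\ge0}\|\nabla S(t)\|_{L^\infty}\le C,
\end{equation}
and the smooth solution of \eqref{strained} satisfies
\begin{equation}\label{growth}
\|\nabla\theta(t)\|_{L^2}\ge\exp(e^{ct})\qquad\text{for all }t\ge0.
\end{equation}
\end{theorem}

In particular, $\|\nabla\theta(t)\|_{L^\infty}$ grows as a double exponential. The mechanism is local and uses no symmetry of the solution.

\begin{corollary}\label{plane}
On $\R^2$ there are $\theta_0\in C_c^\infty$ and a divergence-free strain, supported in a fixed compact set and Lipschitz uniformly in time, for which \eqref{growth} holds.
\end{corollary}

The next lemma shows that the strain alone cannot account for \eqref{growth}, and that the theorem is optimal up to the value of $c$.

\begin{lemma}\label{easy}
Let $S$ be smooth in $z$ and divergence free, with $\sup_t\|\nabla S(t)\|_\infty\le M$. A smooth solution of $\theta_t+S\cdot\nabla\theta=0$ satisfies $\|\nabla\theta(t)\|_\infty\le e^{Mt}\|\nabla\theta_0\|_\infty$. A smooth solution of \eqref{strained} with $|\theta_0|\le1$ satisfies
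\[
\log(e+\|\nabla\theta(t)\|_\infty)\le e^{C(1+M)t}\log(e+\|\nabla\theta_0\|_\infty).
\]
\end{lemma}

\begin{proof}
If $\theta$ is transported by a field $V$, then $\frac{d}{dt}\log\|\nabla\theta\|_\infty\le\|\nabla V\|_\infty$. This gives the first bound. For the second one, add the classical inequality $\|\nabla u\|_\infty\lesssim\log(e+\|\nabla\theta\|_\infty)$, valid when $|\theta|\le1$ (see \cite{MB,KS}).
\end{proof}

{\bf Remark 1.} A log-Lipschitz strain can produce a double exponential gradient with no help from $u$. This is why one has to work in the Lipschitz class when $\theta$ is smooth. The classical upper bound uses the Biot--Savart law only up to a Lipschitz error. Theorem \ref{main} shows that no argument of that kind can improve the double exponential bound on the torus.\smallskip

{\bf Remark 2.} We do not settle the case $S=0$. Our strain is as small as we wish in every $C^\beta$ with $\beta<1$. Its Lipschitz constant, however, is a fixed multiple of $\|\theta_0\|_\infty$, because $S$ cancels the bounded part of $\nabla u$. Its higher derivatives are not bounded in time.\smallskip

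We now describe the proof. As in \cite{D3}, we prescribe the motion, define the strain as the difference between the prescribed velocity and the induced one, and estimate this difference. The source of fast stretching is the logarithmic singularity created by a right angle, which goes back to Bahouri and Chemin \cite{BCh}.

Suppose that near some point $\theta$ is a straight front of relative thickness $e^{-D}$. Fold this front into a right angle on all scales between $1$ and $e^{-L}$, where $L$ is a small multiple of $D$. The corner generates a hyperbolic flow, and in unit time a part of its outgoing side becomes thinner by a factor $e^{-cL}$. Now unfold the front and zoom in on that part. We are back in the original situation, with $D$ multiplied by a constant larger than one. Iteration gives \eqref{growth}, provided that every such cycle takes a bounded time.

This last requirement is the main difficulty. A Lipschitz strain cannot do the folding, since a wedge with an intermediate angle has a normal velocity which is not Lipschitz. So the front has to fold itself. In the corner formation of \cite{D3,KS}, the number $R$ of logarithmic scales occupied by the corner obeys $\dot R\sim R$. Reaching $R=L$ then takes time $\log L$, which is too long. Our new ingredient is a \emph{folding wave}, in which about $\sqrt R$ scales turn at once. It travels towards small scales with speed $\dot R\sim R^{3/2}$, and therefore reaches any scale in bounded time. Its mirror image, run backwards in time, unfolds the corner.

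The paper is organized as follows. In section 2 we compute the velocity of a thin front. In section 3 we construct the folding wave and close the cycle. In section 4 we realize this cycle by an incompressible flow and show that it makes the front thinner. Theorem \ref{main} and corollary \ref{plane} are proved in section 5.

\section{Velocity field generated by a thin front}

We identify vectors with complex numbers, so $z=x+iy$ and $\bar u=u_1-iu_2$. For a real function $k$ and a point $z$ off its graph, put
\[
\cC_k(z)=\int_{|\xi-x|<1}\frac{d\xi}{\xi+ik(\xi)-z}.
\]
A smooth front is an average of patches. Hence its velocity can be computed one level curve at a time.

\begin{lemma}\label{layers}
Let $\theta\in C^\infty(\T^2)$. Assume that $|\nabla\theta|\le M$ outside the strip $|y|\le2$, and that in this strip
\begin{equation}\label{cake}
\theta(x,y)=\int_0^1 \mathbf 1_{\{y>k_\alpha(x)\}}\,d\alpha,
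\end{equation}
where the $k_\alpha$ are smooth periodic functions with disjoint graphs and $|k_\alpha|\le1$. Then
\[
\partial_y\bar u(z)=i\int_0^1\cC_{k_\alpha}(z)\,d\alpha+O(1+M),\qquad z\in[-4,4]^2.
\]
\end{lemma}

\begin{proof}
We have $\partial_y\bar u=\mathcal K*\partial_y\theta$, where the periodic kernel $\mathcal K(z)$ equals $-i/z+O(1)$ near the origin and is bounded away from the lattice. The part of $\partial_y\theta$ outside the strip contributes $O(M)$. In the strip, $\partial_y\theta$ is the measure $\int_0^1\delta(y-k_\alpha(x))\,d\alpha$, which has mass $8$. Integrating the kernel against it gives the formula.
\end{proof}

The next estimate is a version for graphs of the bounds in \cite{BC} and of the key lemma in \cite{KS}. An integral over an empty set is zero.

\begin{lemma}\label{cauchy}
Let $0<\rho\le1$ and let $k\in C^2(\R)$ satisfy
\begin{equation}\label{conormal}
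|k(\xi)|\le M(|\xi|+\rho),\qquad |k'(\xi)|\le M,\qquad |k''(\xi)|\le\frac{M}{|\xi|+\rho}.
\end{equation}
Then, for every $z$ off the graph,
\[
\cC_k(z)=\int_{|z|+\rho<|\xi|<1}\frac{d\xi}{\xi+ik(\xi)}+O(1),
\]
where the constant depends only on $M$.
\end{lemma}

\begin{proof}
Write $\zeta(\xi)=\xi+ik(\xi)$ and $d=\min(1,(|x|+\rho)/2)$. On the interval $|\xi-x|<d$ we have $|k''|\le M/d$, and we use the identity
\[
\frac1{\zeta(\xi)-z}=\frac1{\zeta'(x)}\left(\frac{\zeta'(\xi)}{\zeta(\xi)-z}+\frac{\zeta'(x)-\zeta'(\xi)}{\zeta(\xi)-z}\right).
\]
The second fraction in the brackets is at most $M/d$, because $|\zeta(\xi)-z|\ge|\xi-x|$. The first one integrates to the increment of $\log(\zeta-z)$. The real part of this increment is bounded, since the two numbers $|\zeta(x\pm d)-z|$ are at least $d$ and differ by $O(d)$. Its imaginary part is at most $2\pi$ in absolute value, since the graph misses a vertical ray issued from $z$.

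Now let $d\le|\xi-x|<1$. Then $|x|+|\xi|+\rho\lesssim|\xi-x|$ and $|y|\le|\zeta-z|+|k(\xi)|$, so
\[
|\zeta(\xi)-z|\gtrsim|z|+|\xi|+\rho.
\]
Thus the points with $|\xi|\le2(|z|+\rho)$ contribute $O(1)$. At the remaining points, $(\zeta-z)^{-1}=\zeta^{-1}+O(|z|/\xi^2)$, and the error has bounded integral. Finally, the set $\{|\xi|>2(|z|+\rho),\,|\xi-x|<1\}$ differs from $\{|z|+\rho<|\xi|<1\}$ by a set on which $\int d\xi/|\xi|\lesssim1$.
\end{proof}

Suppose that a curve is given by its slopes as seen from the origin:
\[
k(x)=x\,p_\pm(s)\quad\text{for }\pm x>0,\qquad s=\log(1/|x|).
\]
Then, with $G(p)=(1+ip)^{-1}$,
\begin{equation}\label{quadr}
\int_{e^{-s}<|\xi|<1}\frac{d\xi}{\xi+ik(\xi)}=\int_0^s\bigl(G(p_+)-G(p_-)\bigr)\,ds'.
\end{equation}
If we call this number $a-ib$, the two lemmas say that on the scale $e^{-s}$ the velocity has the same gradient as the linear field $(ax+by,\,bx-ay)$, up to a bounded error. For the right angle $p_\pm=\pm1$ one has $G(1)-G(-1)=-i$, and so $a=0$, $b=s$.

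\section{The dynamics of slopes: folding and unfolding of a straight front}

A graph $y=xp(s,t)$ moves with the field $(ax+by,\,bx-ay)$ if and only if the expression
\[
\cE[p]=p_t-b(1-p^2)+2ap-(a+bp)p_s
\]
vanishes. A related effective system was derived by Elgindi and Jeong \cite{EJ} for patches that have a corner initially. We will need approximate solutions with bounded errors.

In this section $L$ is a large parameter, and no constant depends on $L$, $s$ or $t$. We write $f=O_*(M)$ if $|\partial_s^jf|\le C_jM$ for every $j\ge0$.

\begin{definition}
Let $p_\pm,a,b$ be real functions of $(s,t)$, $s\ge0$, which are smooth in $s$ and piecewise smooth in $t$, with $p_\pm$ continuous in $t$. We call them an \emph{admissible motion} if the following holds.
\begin{itemize}
\item[(A1)] $|p_\pm|\le2$, and $p_\pm$, $a_s$, $b_s$ are $O_*(1)$. For some constant $K_0$ and all $s\ge K_0L$, the four functions do not depend on $s$ and $p_+=p_-$.
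\item[(A2)] $a-ib=\int_0^s(G(p_+)-G(p_-))\,ds'+O(1)$.
\item[(A3)] $\cE[p_\pm]=O_*(1)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{cycle}
There is an absolute constant $C_0$ with the following property. Let $\nu_0>0$ be sufficiently small. For all large $L$ there is an admissible motion on an interval $[0,T]$, $4\le T\le6$, with constants depending only on $\nu_0$, such that
\begin{itemize}
\item[(i)] $p_\pm=0$ at $t=0$ and at $t=T$;
\item[(ii)] $p_\pm=\pm1$, $a=0$ and $b=s$ when $s\le L/2$ and $t\in J=[T/2-1,T/2+1]$;
\item[(iii)] $\displaystyle\int_{[0,T]\setminus J}\max_{0\le j\le3}\sup_s|\partial_s^j(a+bp_\pm)|\,dt\le C_0\nu_0L$.
\end{itemize}
\end{proposition}

The rest of the section contains the proof.

\subsection{The folding wave}\label{wave}

The wave will be located at $s=R(t)$ and will have width $1/\nu$. Fix a smooth function $m$ such that $m(X)=2X$ near zero, $m(X)=1$ for $X\ge1$, and $\min(X,1)\le m(X)\le\min(2X,1)$. For $R\ge R_0=\nu_0^{-2}$ put
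\[
\nu(R)=\nu_0\,m\Bigl(\frac1{\nu_0\sqrt R}+\frac RL\Bigr),\qquad \kappa(R)=\frac{R\nu'(R)}{\nu(R)}.
\]
Then $R^{-1/2}\le\nu\le\nu_0$, and $\nu=\nu_0$ for $R\ge L$. Both $\kappa$ and $R\kappa'$ are bounded by an absolute constant. Let
\[
\dot R=R/\nu(R),\qquad R(1)=R_0,
\]
and define $t_1$ by $R(t_1)=L$. We have
\begin{equation}\label{times}
t_1-1=\int_{R_0}^L\frac{\nu\,dR}R\le\int_{R_0}^L\Bigl(\frac2{R^{3/2}}+\frac{2\nu_0}L\Bigr)dR\le6\nu_0\le1,\qquad
\int_1^{t_1}R\,dt=\int_{R_0}^L\nu\,dR\le\nu_0L.
\end{equation}
Set $T=2(t_1+1)$ and $R_*=R(T/2)=e^{1/\nu_0}L$. We use the notation
\[
N=1/\nu,\qquad\gamma=N/R,\qquad\sigma=(s-R)/N.
\]
The inequality $N\le\sqrt R$ means that $\gamma N\le1$. This is what makes all second order terms below bounded. Direct differentiation gives
\begin{equation}\label{derivs}
\sigma_t=-R+N\kappa\sigma,\qquad \dot\nu=\kappa,\qquad \dot\kappa=O(N),\qquad\dot\gamma=-\gamma N(1+\kappa)=O(1).
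\end{equation}

Until the end of this subsection, primes denote derivatives in $\sigma$. The main profile is
\begin{equation}\label{profile}
P=-\tanh w,\qquad\text{where}\quad w-\nu\log\cosh w=\sigma.
\end{equation}
It decreases from $1$ to $-1$ and solves
\begin{equation}\label{odeP}
(1+\nu P)P'+1-P^2=0.
\end{equation}
Define
\[
a_1=\int_{-\infty}^\sigma\Bigl(\frac1{1+P^2}-\frac12\Bigr),\qquad b_1=\sigma+\int_{-\infty}^\sigma\Bigl(\frac P{1+P^2}-\frac12\Bigr),
\]
so that $(a_1-ib_1)'=G(P)-G(-1)$. Define the correctors $A$ and $B$ by
\begin{align}
A'-2PA&=\kappa\sigma P'-b_1(1-P^2)+2a_1P,& A(0)&=0,\label{odeA}\\
B'+2B&=-2a_1,& B(-\infty)&=0.\label{odeB}
\end{align}
We regard all these as functions of $(\sigma,\nu,\kappa)$, where $0\le\nu\le1/2$ and $\kappa$ is bounded. There are smooth functions $a_\infty(\nu)$ and $b_\infty(\nu)$ such that
\begin{equation}\label{tails}
\begin{aligned}
&P-1,\quad a_1,\quad b_1-\sigma,\quad A,\quad B&&\text{are }O(e^{-c|\sigma|})\text{ for }\sigma\le0,\\
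&P+1,\quad a_1-a_\infty,\quad b_1-b_\infty,\quad A+a_\infty,\quad B+a_\infty&&\text{are }O(e^{-c|\sigma|})\text{ for }\sigma\ge0,
\end{aligned}
\end{equation}
together with all derivatives in $(\sigma,\nu,\kappa)$ and with absolute constants. For $P$, $a_1$ and $b_1$ this follows from $|w|\ge2|\sigma|/3$. For $A$ and $B$ it follows from variation of constants. Indeed, the homogeneous solution $\exp(2\int_0^\sigma P)$ of \eqref{odeA} is comparable to $e^{-2|\sigma|}$, and the right-hand sides of both \eqref{odeA} and \eqref{odeB} converge exponentially to $0$ at $-\infty$ and to $-2a_\infty$ at $+\infty$. The correctors $A$ and $B$ thus have the same limit at $+\infty$, so the front is straight ahead of the wave.

Now put
\begin{equation}\label{ansatz}
p_+=P+\gamma A,\qquad p_-=-1+\gamma B,\qquad a=Na_1,\qquad b=R+Nb_1.
\end{equation}
Since $\gamma\le\nu_0$ and $\partial_s=\nu\partial_\sigma$, the bounds in (A1) hold if $\nu_0$ is small.

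We check (A3) using \eqref{derivs} and the relations $\gamma R=N$, $\gamma N\le1$. The factors $\sigma$ and $b_1$ are unbounded, but below they always multiply a function that decays in the corresponding direction. For $p=p_+$,
\begin{align*}
p_t&=-RP'+N(\kappa\sigma P'-A')+O_*(1),\\
b(1-p^2)&=R(1-P^2)+N\bigl(b_1(1-P^2)-2PA\bigr)+O_*(1),\\
2ap&=2Na_1P+O_*(1),\\
(a+bp)p_s&=R\nu PP'+O_*(1).
\end{align*}
In $\cE[p_+]$, the terms with the factor $R$ cancel by \eqref{odeP}, and those with the factor $N$ cancel by \eqref{odeA}. For $p=p_-$, the same four quantities equal $-NB'$, $2NB$, $-2Na_1$ and $0$, up to $O_*(1)$. Hence $\cE[p_-]=O_*(1)$ by \eqref{odeB}.

To check (A2), consider
\[
G(P+\gamma A)-G(-1+\gamma B)-\bigl(G(P)-G(-1)\bigr).
\]
For $\sigma\le0$ this is $O(\gamma(|A|+|B|))$. For $\sigma\ge0$, differentiation in $\gamma$ shows that it is $O(\gamma(|P+1|+|A-B|))$. By \eqref{tails}, its integral in $s$ is $O(\gamma N)=O(1)$. Moreover,
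\[
\int_0^s\bigl(G(P)-G(-1)\bigr)ds'=N(a_1-ib_1)\Big|_{-R/N}^{\sigma}=a-ib+O(Ne^{-cR/N}).
\]
The last error is bounded because $R/N\ge N$.

Finally, we remove the tails. Using fixed cutoff functions of $s/R$, we keep \eqref{ansatz} for $3R/4\le s\le3R/2$ and replace $(p_+,p_-,a,b)$ by
\[
(1,-1,0,s)\quad\text{for }s\le R/2,\qquad(-1-\gamma a_\infty,\,-1-\gamma a_\infty,\,Na_\infty,\,R+Nb_\infty)\quad\text{for }s\ge2R.
\]
The changes take place where $|\sigma|\ge\sqrt R/4$. By \eqref{tails}, they and their derivatives are bounded by a power of $R$ times $e^{-c|\sigma|}$. Hence they do not affect (A2) or (A3).

We have obtained an admissible motion for $1\le t\le T/2$, which we call the \emph{wave}. It satisfies, with an absolute constant,
\begin{equation}\label{speed}
|\partial_s^j(a+bp_\pm)|\le CR,\qquad 0\le j\le3.
\end{equation}

\subsection{The tip of the corner}\label{tip}

We want to continue the motion by reflection, so we need to arrive at an even curve. In this subsection $L\le R\le R_*$ and $\nu=\nu_0$, and the constants may depend on $\nu_0$. We keep the function $b$ from the wave and take $a=0$. Notice that $b=\min(s,R)+O(1)$.

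Fix a smooth function $W$ with $0\le W'\le\nu$ such that $W(\mu)=\nu\mu$ for $\mu\le-1$ and $W(\mu)=0$ for $\mu\ge1$. Let $p_\pm=-\tanh w_\pm$, where $w=w_\pm(s,t)$ is the unique solution of
\begin{equation}\label{implicit}
w=\pm W(\mu)+\nu(R_*-R),\qquad\mu=s-R_*+\log\cosh w.
\end{equation}
Put $Z=1\mp W'(\mu)\tanh w\ge1/2$. Since $\nu\dot R=R$, we have $w_t=-R/Z$ and $w_s=\pm W'/Z$. So all $s$-derivatives of $w$ are bounded, and
\[
1-p^2+pp_s=\frac{1+w_s\tanh w}{\cosh^2w}=\frac1{Z\cosh^2w},\qquad p_t=\frac R{Z\cosh^2w}.
\]
Therefore
\begin{equation}\label{restip}
\cE[p_\pm]=\frac{R-b}{Z\cosh^2w_\pm}.
\end{equation}
From $W(\mu)=\min(\nu\mu,0)+O(1)$, $0\le\log\cosh w\le|w|$ and $\nu\le1/2$, we get
\begin{equation}\label{wbounds}
\begin{aligned}
&w_+\le-c(R-s)+C,\qquad w_-\ge c(R-s)-C&&\text{for }s\le R,\\
&w_\pm\ge\nu\min(s-R,\,R_*-R)-C&&\text{for }s\ge R.
\end{aligned}
\end{equation}
Also $w_+=w_-=\nu(R_*-R)$ for $s\ge R_*+1$, which gives (A1). Condition (A3) follows from \eqref{restip} and \eqref{wbounds}, because $|R-b|\lesssim1+\max(R-s,0)$. Next, by \eqref{wbounds},
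\[
G(p_+)-G(p_-)=
\begin{cases}
-i+O(e^{-c(R-s)}),&s\le R,\\
O(e^{-c(s-R)}+e^{-c(R_*-R)}),&R\le s\le R_*+1,\\
0,&s\ge R_*+1.
\end{cases}
\]
The integral of this over $[0,s]$ is $-i\min(s,R)+O(1)$, which gives (A2).

As before, we use a cutoff on $L/2\le s\le3L/4$ to make $p_\pm=\pm1$ for $s\le L/2$. This change is exponentially small in $L$. We call the resulting admissible motion the \emph{tip}. When $R=R_*$, equation \eqref{implicit} gives $w_-=-w_+$. Hence
\begin{equation}\label{even}
p_+=-p_-\qquad\text{at }t=T/2.
\end{equation}

\subsection{Closing the cycle}

We first pass from the wave to the tip while $L\le R\le2L$. In this range $R_*-R\ge L$, so $w_-\ge\nu L$. At the points where $\mu\le-1$, the equation for $w_+$ is the same as the equation for $w$ in \eqref{profile}. At the other points $w_+\ge\nu(L-1)$, and $w\ge w_+$ because $W(\mu)\le\nu\mu$. Thus the slopes of the tip are
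\[
p_+=P+O_*(e^{-cL}),\qquad p_-=-1+O_*(e^{-cL}).
\]
Here $N=1/\nu_0$ is a constant. So the two motions have the same $b$, their slopes differ by $O_*(1/L)$, and their coefficients $a$ differ by $O_*(1)$.

Take their convex combination, with a weight that is a smooth function of $R/L$ and passes from the wave to the tip. The time derivative of this weight is bounded. The value of $\cE$ for the combination differs from the combination of the two values by $O_*(1)$, because $b=O_*(L)$. The integrand in (A2) changes by $O(1/L)$ on an interval of length $O(L)$. So the combination is admissible. For $R\ge2L$ we use the tip.

For $0\le t\le1$ put $p_\pm(s,t)=t\,p_\pm(s,1)$ and $a=b=0$. This is admissible, since $p_+=p_-$ for $s\ge2R_0$. Finally, for $T/2<t\le T$ put
\[
p_\pm(s,t)=-p_\mp(s,T-t),\qquad a(s,t)=-a(s,T-t),\qquad b(s,t)=b(s,T-t).
\]
This substitution preserves $\cE$. It preserves (A2) as well, because $G(-p)=\overline{G(p)}$. The slopes are continuous at $T/2$ by \eqref{even}. Properties (i) and (ii) hold by construction, since $J=[t_1,T-t_1]$. Property (iii) follows from \eqref{times} and \eqref{speed}. Proposition \ref{cycle} is proved.

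\section{The flow that carries the front and its action on nearby curves}

For an interval $I$ of length $2r$, we use the scale invariant norm
\[
\|g\|_I=\max_{0\le j\le2}\ r^{j-1}\sup_I|g^{(j)}|.
\]

\begin{proposition}\label{flow}
There are absolute constants $K,C\ge1$ with the following property. For every sufficiently large $L$, there exist $T\in[4,6]$, a divergence-free field $U(z,t)$ supported in $(-1,1)^2$, and a function $h(x,t)$ supported in $|x|<1$, both smooth in space and piecewise smooth in $t\in[0,T]$, such that the following holds with $\rho=e^{-KL}$.
\begin{itemize}
\item[(a)] The flow of $U$ maps the line $y=0$ onto the graph of $h(\cdot,t)$, and $h(\cdot,0)=h(\cdot,T)=0$. The function $h(\cdot,t)$ satisfies \eqref{conormal} with $M=C$.
\item[(b)] For all $z$ and $t$,
\[
|U|+|\curl U|+\left|\partial_y\bar U(z,t)-i\int_{|z|+\rho<|\xi|<1}\frac{d\xi}{\xi+ih(\xi,t)}\right|\le C.
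\]
\item[(c)] If $\delta=\|g\|_{[-1,1]}\le e^{-4KL}$, the flow maps the graph of $g$ onto the graph of a function $h(\cdot,t)+\tilde g(\cdot,t)$, where
\[
\|\tilde g(\cdot,t)\|_{[-1,1]}\le e^{KL}\delta,\qquad\|\tilde g(\cdot,T)\|_{I_*}\le e^{-L/10}\delta.
\]
Here $I_*=[x_*/2,\,3x_*/2]$ and $x_*=e^{-L/40}$.
\end{itemize}
\end{proposition}

\begin{proof}
Take the motion from proposition \ref{cycle}. The absolute constant $\nu_0$ will be fixed in the last step, and $K\ge K_0$ is chosen after it. Put $\rho_0=e^{-K_0L}$. By (A1)--(A3), the functions $a$, $b$, $\partial_tp_\pm$ and all their $s$-derivatives are $O(1+\min(s,L))$.\smallskip

\emph{Construction.} Let $\chi_0$ be a smooth cutoff, $0\le\chi_0\le1$, which equals $1$ for $|x|\le1/8$ and $0$ for $|x|\ge1/4$. Let $\beta\in C_c^\infty(1/2,1)$ satisfy $0\le\beta\le4$ and $\int\beta=1$. Define
\[
h(x,t)=\chi_0(x)\,x\,p_\pm(\log(1/|x|),t)+\lambda(t)\beta(x),\qquad\pm x>0,
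\]
where $\lambda$ is determined by $\int h\,dx=0$. Then $|\lambda|\le1/8$, $|\dot\lambda|\lesssim1$ and $|h|\le1/2$. The function $h$ is linear for $|x|\le\rho_0$. By (A1), it satisfies \eqref{conormal}.

Fix a function $n(z)\le\max(|x|,|y|)$ which is homogeneous of degree one, smooth and positive away from the origin, and equal to $|x|$ for $|y|\le3|x|$. Let $\chi\in C_c^\infty(-1,1)$ equal $1$ on $[-2/3,2/3]$. Put
\[
\psi=\chi(x)\chi(y)\Bigl(\frac b2(x^2-y^2)-axy\Bigr),\qquad E(x,t)=\int_{-1}^xh_t\,d\xi-\psi(x,h(x,t),t),
\]
where $a$ and $b$ are evaluated at $s=\log(1/n(z))$. Define
\[
U=\nabla^\perp\Psi,\qquad\Psi=\psi+\chi(y)E(x,t).
\]
The function $\psi$ is a polynomial near the origin, and $E$ vanishes near $x=\pm1$. So $U$ is smooth and is supported in the square. By construction, $h_t=\frac d{dx}\Psi(x,h(x,t),t)$. This says exactly that $U$ transports the graph of $h$, and (a) follows.\smallskip

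\emph{Proof of (b).} For $|x|\le1/8$, the function $\psi$ equals $x^2(\frac12b(1-p^2)-ap)$ on the graph. Therefore
\[
E_x=x\Bigl(\cE[p]+\frac12b_s(1-p^2)-a_sp\Bigr),\qquad p=p_\pm.
\]
The bracket is $O_*(1)$, and it does not depend on $x$ for $|x|\le\rho_0$. For $|x|\ge1/8$, all derivatives of $E$ in $x$ are bounded. Hence $E$ is bounded in $C^2$. Since $a_s,b_s=O_*(1)$, it follows that $|U|\lesssim1$ and that in the square
\[
\nabla U=\begin{pmatrix}a&b\\ b&-a\end{pmatrix}+O(1).
\]
Thus $\curl U=O(1)$ and $\partial_y\bar U=i(a-ib)+O(1)$. Now apply (A2) and \eqref{quadr}. The upper limit $\log(1/n(z))$ can be replaced by $\log(1/(|z|+\rho))$ with a bounded error, because the integrand is bounded and vanishes for $s\ge K_0L$. The cutoff and the bump in the definition of $h$ contribute $O(1)$. Outside the square, both $U$ and the integral vanish.\smallskip

\emph{Proof of (c): linearization.} The formulas above give $|\nabla U|\lesssim L$ and $|\nabla^jU|\lesssim L\rho_0^{1-j}$. Let $\Theta$ be the flow map at time $t$ followed by the map $(x,y)\mapsto(x,y-h(x,t))$. By Gronwall's inequality, the derivatives of $\Theta$ and $\Theta^{-1}$ of order at most four are bounded by $e^{CL}$.

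The map $\Theta$ preserves area and the line $y=0$. Write $\Theta(X,0)=(f(X),0)$. Then $e^{-CL}\le f'\le e^{CL}$ and $\partial_y\Theta_2(X,0)=1/f'(X)$. Taylor's formula in $y$ gives
\[
\Theta(X,g(X))=\Bigl(f(X)+e_1(X),\ \frac{g(X)}{f'(X)}+e_2(X)\Bigr),\qquad\|e_1\|_{C^2}\le e^{CL}\delta,\quad\|e_2\|_{C^2}\le e^{CL}\delta^2.
\]
If $K$ is large, the first component is increasing in $X$. So this curve is the graph of a function $\tilde g$. Put $\hat g=(g/f')\circ f^{-1}$. The formulas for the derivatives of a parametrized curve give
\begin{equation}\label{linear}
\bigl|\tilde g^{(j)}(f(X)+e_1(X))-\hat g^{(j)}(f(X))\bigr|\le e^{CL}\delta^2,\qquad j=0,1,2.
\end{equation}
Since $\|\hat g\|_{C^2}\le e^{CL}\delta$, the first bound in (c) follows.\smallskip

\emph{Proof of (c): the gain.} Let $t=T$. On the graph of $h$ over $0<x\le1/8$ we have $U_1=x(a+bp_+)$. So the particles on this part of the graph move according to
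\[
\dot s=-(a+bp_+).
\]
Let $F_1$ and $F_3$ be the maps generated by this equation before and after the time interval $J$. By (iii), they move each point by at most $C_0\nu_0L$. By (iii) and Gronwall's inequality, the first three derivatives of these maps and of their inverses are at most $C_1e^{C_1\nu_0L}$. Here and below, $C_1$ denotes absolute constants that do not depend on $\nu_0$. During $J$, which has length two, (ii) gives $\dot s=-s$ as long as $s\le L/2$.

Consider a particle whose final position is $x=e^{-s}\in[x_*/4,2x_*]$, so that $s=L/40+O(1)$. If $\nu_0$ is small, its whole trajectory stays in the range $L/100\le s\le L/4$. Its initial position is therefore $e^{-H(s)}$, where
\[
H(s)=F_1^{-1}\bigl(e^2F_3^{-1}(s)\bigr)\ge e^2s-C_1\nu_0L,\qquad|H'|+|H''|+|H'''|\le C_1e^{C_1\nu_0L}.
\]
In terms of $H$,
\[
\hat g(e^{-s})=g(e^{-H(s)})\,e^{s-H(s)}H'(s).
\]
Differentiating this at most twice in $s$, we obtain for $j=0,1,2$
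\[
x_*^{\,j-1}|\hat g^{(j)}(x)|\lesssim\delta\exp\Bigl(-\frac{e^2-2}{40}L+C_1\nu_0L\Bigr),\qquad x\in[x_*/4,2x_*].
\]
Since $(e^2-2)/40>1/8$, we can fix $\nu_0$ so that the right-hand side is $O(\delta e^{-L/8})$. If $K$ is large, then $|e_1|\le x_*/4$, and the error in \eqref{linear} is at most $\delta e^{-L}$. This proves the second bound in (c) for large $L$.
\end{proof}

\section{Construction of the solution and proof of the main theorem}

Fix a large absolute constant $L_0$ and a number $0<r_0\le1$, which will depend on $\varepsilon$. Put $q=1+1/(40K)$ and $x_0=0$, and define
\[
L_n=q^nL_0,\qquad x_{n+1}=x_n+r_ne^{-L_n/40},\qquad r_{n+1}=\tfrac12r_ne^{-L_n/40},\qquad\rho_n=r_ne^{-KL_n}.
\]
Let $I_n=[x_n-r_n,x_n+r_n]$ and $Q_n=I_n\times[-r_n,r_n]$. These squares are nested, and $|x_n-x_m|\le r_m/2$ for $n\ge m$.

Let $U^n,h^n,T_n$ be given by proposition \ref{flow} with $L=L_n$. Put $\tau_0=0$ and $\tau_{n+1}=\tau_n+T_n$. For $\tau_n\le t<\tau_{n+1}$ define
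\[
U(z,t)=r_nU^n\Bigl(\frac{z-x_n}{r_n},\,t-\tau_n\Bigr),\qquad h(x,t)=r_nh^n\Bigl(\frac{x-x_n}{r_n},\,t-\tau_n\Bigr).
\]
We regard $U$ as a field on $\T^2$. During the $n$-th cycle it is supported in $Q_n$.

The initial vorticity is a smooth $8$-periodic function $\theta_0(y)$. It equals $0$ on $[-2,0]$, increases strictly on $[0,\delta_0]$, and equals $1$ on $[\delta_0,2]$, where $\delta_0=r_0e^{-4KL_0}$. On $[2,6]$ it is a fixed function decreasing from $1$ to $0$. Let $\vartheta$ be the solution of
\[
\vartheta_t+U\cdot\nabla\vartheta=0,\qquad\vartheta(\cdot,0)=\theta_0.
\]
It is smooth in $z$ at all times, and it equals $\theta_0$ outside $Q_0$.

For $0<\alpha<1$, follow the level curve $\{\vartheta=\alpha\}$ in the strip $|y|\le2$. We claim that it is always the graph of a function $k_\alpha(\cdot,t)$, and that
\begin{equation}\label{induction}
\|k_\alpha(\cdot,\tau_n)\|_{I_n}\le e^{-4KL_n},\qquad\|k_\alpha(\cdot,t)-h(\cdot,t)\|_{I_n}\le e^{-3KL_n}\quad\text{for }\tau_n\le t\le\tau_{n+1}.
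\end{equation}
The first bound holds for $n=0$. If it holds for some $n$, then proposition \ref{flow}(c) gives the second one. It also gives the first bound for $n+1$, because $I_{n+1}$ is the rescaled interval $I_*$ and $4KL_n+L_n/10=4KL_{n+1}$. This proves the claim. In particular, $\vartheta$ has the form \eqref{cake}.

\begin{lemma}\label{compare}
Let $u=2\pi\nabla^\perp\Delta^{-1}\vartheta$. Then $\|\nabla(U-u)(t)\|_\infty\le C$ for all $t\ge0$, with an absolute constant.
\end{lemma}

\begin{proof}
Let $\tau_n\le t<\tau_{n+1}$. Put $g=k_\alpha-h$ and $d(\xi)=|\xi-x_n|+\rho_n$. We split $I_0$ into the sets $A_m=I_m\setminus I_{m+1}$ for $m<n$, and $A_n=I_n$.

For $m<n$, the function $h$ vanishes on $A_m$, and the curve over $A_m$ has not moved since the time $\tau_{m+1}$. So \eqref{induction} gives, for every $m\le n$,
\[
|g^{(j)}|\le r_m^{1-j}e^{-3KL_m}\quad(j=0,1,2)\qquad\text{and}\qquad\rho_m\le d\le3r_m\qquad\text{on }A_m.
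\]
For the lower bound on $d$ we used that $|\xi-x_n|\ge r_{m+1}/2\ge\rho_m$ when $m<n$. Outside $I_0$, the function $g$ is a constant not exceeding $\delta_0$, and $d\ge r_0/2$. We extend $g$ to $\R$ by this constant, which does not change $\cC_{k_\alpha}$ on $[-4,4]^2$. It follows that
\[
\frac{|g|}d+|g'|+d\,|g''|\lesssim1,\qquad\int_\R\frac{|g|}{d^2}\,d\xi\lesssim\frac{\delta_0}{r_0}+\sum_{m\le n}\frac{r_me^{-3KL_m}}{\rho_m}\lesssim1.
\]
By the first estimate and proposition \ref{flow}(a), lemma \ref{cauchy} applies to $k_\alpha$, with the origin moved to $x_n$ and with $\rho=\rho_n$. By the second estimate, we can replace $k_\alpha$ by $h$ in the resulting integral. Thus, uniformly in $\alpha$,
\[
\cC_{k_\alpha}(z)=\int_{|z-x_n|+\rho_n<|\xi|<1}\frac{d\xi}{\xi+ih(x_n+\xi,t)}+O(1).
\]
The part of this integral with $|\xi|>r_n$ vanishes, since the integrand is odd there. The remaining part is the rescaled integral from proposition \ref{flow}(b). By lemma \ref{layers}, we get $\partial_y(U-u)=O(1)$. The field $U-u$ is divergence free and has bounded curl. Hence $\partial_x(U-u)=O(1)$ as well.
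\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $\tau_n\le t<\tau_{n+1}$. By \eqref{induction}, for every $x\in I_n$ the function $\vartheta(x,\cdot,t)$ rises from $0$ to $1$ on an interval of length $2r_ne^{-3KL_n}$. By the Cauchy--Schwarz inequality,
\[
\|\partial_y\vartheta(t)\|_{L^2(Q_n)}^2\ge|I_n|\,\frac{e^{3KL_n}}{2r_n}=e^{3KL_n}.
\]
Since $t<6(n+1)$, we have $KL_n\ge q^{n+1}\ge q^{t/6}$. So $\vartheta$ satisfies \eqref{growth} with $c=\frac16\log q$. It solves \eqref{strained} with the strain $U-u$, which is uniformly Lipschitz by lemma \ref{compare}.

It remains to make the strain small. The velocity of $\theta_0$ is a shear $u_0=(v(y),0)$ with $|v'|\le2\pi$. Let $\eta$ be a smooth cutoff which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put
\[
\widetilde S=U-(u-u_0)-\bigl(\eta(y/r_0)(v(y)-v(0)),\,0\bigr).
\]
This field is divergence free, and $|\nabla\widetilde S|\le C$. We also have $|\widetilde S|\lesssim r_0$. Indeed, $|U|\lesssim r_0$ by proposition \ref{flow}(b), and $u-u_0$ is generated by a bounded vorticity supported in $Q_0$. Next,
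\[
u+\widetilde S=U+(v(0),0)+\bigl((1-\eta(y/r_0))(v(y)-v(0)),\,0\bigr).
\]
The last term is supported in $|y|\ge r_0$, where $\vartheta$ does not depend on $x$. Therefore
\[
\theta(x,y,t)=\vartheta(x-v(0)t,y,t),\qquad S(x,y,t)=\widetilde S(x-v(0)t,y,t)
\]
solve \eqref{strained}. Choosing $r_0$ small gives \eqref{lip}.
\end{proof}

\begin{proof}[Proof of corollary \ref{plane}]
Take $r_0=1$ and a function $\phi\in C_c^\infty((-2,2)^2)$ which equals $1$ on $Q_0$. The function $\phi\vartheta=\phi\theta_0+(\vartheta-\theta_0)$, extended by zero from $[-4,4]^2$ to the plane, is transported by $U$ and satisfies \eqref{growth}. Let $u_*$ be its planar velocity.

The contribution of $\phi\theta_0$ to $u_*$ is a fixed smooth field. The contribution of $\vartheta-\theta_0$ differs from $u-u_0$ on $[-4,4]^2$ by a field that is bounded in $C^1$ uniformly in time. By lemma \ref{compare}, $U-u_*$ is bounded and uniformly Lipschitz on this square. Multiply its stream function, normalized to vanish at the origin, by a cutoff which equals $1$ on $[-2,2]^2$ and is supported in $(-4,4)^2$. This gives the required strain.
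\end{proof}

\end{document}
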